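\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{result}{Main result}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{assum}{Assumption}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\pb}{p^{\mathrm b}}
\newcommand{\jet}{\operatorname{jet}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Non-equilibrium steady states of anharmonic chains coupled to heat baths with non-rational memory}
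\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a pinned anharmonic chain whose ends are coupled to Gaussian heat baths at arbitrary temperatures has a unique steady state, without assuming that the baths have rational spectral densities. Every solution converges to this state in total variation. The convergence is exponential for exponentially decaying memory and polynomial for power-law memory. The potentials are smooth and otherwise subject only to growth conditions, which allow Fermi--Pasta--Ulam--Tsingou interactions. We lift the chain to a Markov process on a Hilbert space and couple two copies by a control whose effect on the memory is reimbursed by a Cameron--Martin shift. Recurrence comes from a dissipation inequality and an observability estimate at high energy.
\end{abstract}

\noindent\textbf{Keywords:} Non-equilibrium steady state; generalized Langevin equation; anharmonic chain; Markovian lift; generalized coupling.

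\section{Introduction}

A basic model of heat conduction is the following chain of $n\geq2$ oscillators, forced at its two ends:
\begin{equation}\label{chain}
\dot q_i=p_i,\qquad \dot p_i=-\nabla_{q_i}\Phi(q)+\delta_{i1}f_1+\delta_{in}f_n,\qquad i=1,\dots,n,
\end{equation}
where the forces exerted by the heat baths are
\begin{equation}\label{bath}
f_j(t)=F_j(t)-\int_0^tK_j(t-s)p_j(s)\dd s,\qquad j\in\{1,n\}.
\end{equation}
Here $q_i,p_i\in\R^d$, and $\Phi(q)=\sum_{i=1}^nU(q_i)+\sum_{i=1}^{n-1}V(q_{i+1}-q_i)$ consists of a pinning potential $U$ and an interaction potential $V$. The $F_j$ are independent centered stationary Gaussian processes with
\begin{equation}\label{fdt}
\bE[F_j(t)F_j(s)^\top]=T_jK_j(t-s)I_{d\times d},
\end{equation}
and $T_1,T_n>0$ are the temperatures. Such equations arise when the ends of the chain are coupled linearly to thermal wave fields and the fields are eliminated \cite{JP98,EPR99a}. If the spectral densities $\hat K_j$ are rational, for example if $K_j(t)=e^{-|t|}$, finitely many auxiliary variables turn the system into a diffusion. For other kernels this reduction is not available.

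When $T_1=T_n$, the Gibbs state is stationary. When $T_1\neq T_n$, there is no formula for a steady state, and even its existence has to be proved. The introduction of Hairer's paper \cite{Hai05} records relaxation for the non-Markovian Langevin equation out of equilibrium as an open problem. We solve this problem for the class of chains and baths described below.

\begin{result}[Rough statement of Theorem~\ref{main}]
Let $U$ and $V$ grow like $|r|^{k_0}$ and $|r|^k$, where $2\leq k_0\leq k$. Suppose that the spectral densities are positive and behave like $\omega^{-2m}$ at infinity for an integer $m\geq1$ with $m(k-2)<k$. Suppose also that the memory decays faster than $t^{-3/2}$. Then, for any temperatures, \eqref{chain}--\eqref{bath} has a unique steady state, and every solution converges to it in total variation, at a rate governed by the decay of the memory.
\end{result}

The inequality $m(k-2)<k$ is automatic in two cases. The first is $m=1$, which covers kernels with a corner at the origin, such as $(1+|t|)^{-2}$ and $(1-|t|)_+^2$, for every degree of anharmonicity. The second is $k=2$, which covers asymptotically harmonic chains with baths of every order $m$. We need neither a small parameter nor any convexity of the potentials. The cases that we do not reach are listed in Section~\ref{limits}.

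The closest earlier results are the following.
\begin{itemize}
\item \underline{General memory at equilibrium.} Jak\v{s}i\'c and Pillet \cite{JP97,JP98} proved return to equilibrium for a finite Hamiltonian system coupled to a reservoir at one temperature. Power-law memory with an additional instantaneous friction was studied in \cite{GHMN20,HMN23}. In these works the invariant state is known explicitly.
\item \underline{Rational memory out of equilibrium.} Eckmann, Pillet and Rey-Bellet \cite{EPR99a,EPR99b} proved existence and uniqueness of the steady state for asymptotically harmonic chains. Eckmann and Hairer \cite{EH00} treated strongly anharmonic chains. Rey-Bellet and Thomas \cite{RT02} proved exponential convergence when $2\leq k_0\leq k$. All of these papers use the reduction to a finite-dimensional diffusion.
\item \underline{Memoryless baths and linear systems.} Chains and networks with Langevin baths were treated in \cite{Ca07,CEHR18,Ra19}. For harmonic systems with infinite reservoirs, the steady state is Gaussian and can be computed \cite{SL77}.
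\item \underline{Couplings for equations with memory.} Generalized couplings give ergodicity for equations with fractional noise \cite{Hai05}, for delay equations \cite{HMS11,BKS20}, and for lifts of stochastic Volterra equations with exponentially decaying kernels \cite{Ham26}. These results do not address a Hamiltonian chain in which noise and friction act only at the ends.
\end{itemize}
To our knowledge, Theorem~\ref{main} is the first non-perturbative result on existence, uniqueness and relaxation for anharmonic chains between non-rational baths at different temperatures.

Our starting point is Hamaguchi's proof of weak uniqueness for stochastic Volterra equations \cite{Ham23}. There the memory is lifted to a Hilbert space, and two lifted processes are compared by the \emph{Control-and-Reimburse} (C-n-R) strategy of Kulik and Scheutzow \cite{KuSc20}. A control brings the two processes together, and a change of measure pays for the control. We apply this idea to long-time behaviour. Our kernels need not be completely monotone, so we use the familiar lift by the shift semigroup (see \cite{BDK22}). Its state is the force that the past will exert in the future.

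Three obstacles remain. First, the lift is infinite dimensional while the noise is finite dimensional. We show that it suffices to match finitely many coordinates: the remaining difference is then a Cameron--Martin shift of the noise. Second, the control must cross the chain, which it does through the interaction forces, as in \cite{EPR99b}. Third, we have no invariant density and no Lyapunov function. Instead we bound the time average of a filtered boundary velocity, and we show that this quantity detects high energy anywhere in the chain. The rescaling in that step is taken from \cite{RT02}. The organization of the coupling into repeated attempts follows \cite{Hai05}, and the use of Brouwer's theorem follows the notion of solid controllability in \cite{AKSS07,Sh17}.

Section~\ref{sol} constructs the lift, Section~\ref{results} states the results, and Section~\ref{proof} proves them. The Appendix contains a spectral factorization and a controllability lemma.

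\subsection*{Notations}

Bath quantities are written as pairs, such as $f=(f_1,f_n)$ and $\pb=(p_1,p_n)$, and kernels act on pairs diagonally. We put $H(q,p)=|p|^2/2+\Phi(q)$, $\partial=\mathrm d/\mathrm dt$, $\hat g(\omega)=\int e^{-\mathrm i\omega t}g(t)\dd t$ and
\[
\jet g(t)=(g(t),g'(t),\dots,g^{(m-1)}(t)),\qquad e_m(t)=\frac{t^{m-1}e^{-t}}{(m-1)!}\mathbf 1_{\{t\geq0\}}.
\]
Thus convolution with $e_m$ inverts $(1+\partial)^m$ under zero initial conditions. Functions on $\R_+$ are extended by zero. Derivatives of kernels are taken on $(0,\infty)$, and their values at $0$ are right limits.

We write $W^{m,2}$ for Sobolev spaces, $|A|$ for Lebesgue measure, $d_\TV(\mu,\mu')=\sup_A|\mu(A)-\mu'(A)|$, and $d_{\mathrm{BL}}$ for the bounded Lipschitz distance. The positive constants $c,C$ may change from line to line. They do not depend on time or on the initial state.

\section{Solution concepts for the chain and its lift}\label{sol}

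\begin{assum}\label{A1}
$U,V\in C^\infty(\R^d)$, and there are $2\leq k_0\leq k$ and $a_U,a_V>0$ such that, as $|r|\to\infty$,
\[
\nabla U(r)=a_U|r|^{k_0-2}r+o(|r|^{k_0-1}),\qquad \nabla V(r)=a_V|r|^{k-2}r+o(|r|^{k-1}).
\]
\end{assum}
Adding constants, we assume $U,V\geq1$, so that $H\geq1$.

\begin{assum}\label{A2}
There are an integer $m\geq1$ and $\alpha>1$ such that each $K_j$ is real, even, continuous and integrable, with
\[
\hat K_j(\omega)=\frac{\gamma_j+\hat L_j(\omega)}{(1+\omega^2)^m}>0\qquad\text{for all }\omega\in\R.
\]
Here $\gamma_j>0$, and $L_j$ is real and even with $(1+|t|)^\alpha L_j\in L^2(\R)$.
\end{assum}
We speak of the \emph{exponential case} if moreover $e^{\lambda|t|}L_j\in L^2(\R)$ for some $\lambda>0$ and both $j$. Every positive rational spectral density that vanishes at infinity has this form for some $m$. Since $\hat L_j$ is continuous and vanishes at infinity, Assumption~\ref{A2} implies
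\begin{equation}\label{lower}
\hat K_j(\omega)\geq c(1+\omega^2)^{-m}.
\end{equation}

We treat the two rates together by fixing a weight $w$ and an exponent $\sigma>1$.
\begin{itemize}
\item For a polynomial rate, fix $0<\beta<\beta_0<\alpha-1$, and put $w(t)=(1+|t|)^{\beta_0}$ and $\sigma=\alpha-\beta_0$.
\item In the exponential case, put $w(t)=e^{\beta_0|t|}$ and $\sigma=2$, with $\beta_0>0$ small.
\end{itemize}
Let $\cA$ be the space with norm $\|g\|_\cA=\|w(t)(1+|t|)^\sigma g(t)\|_{L^2(\R)}$. Then $\|wg\|_{L^1}\leq C\|g\|_\cA$. For $\phi\in W^{m,2}(\R_+)$, let $\|\phi\|$ be the usual norm, and put
\[
\|\phi\|_w^2=\sum_{\nu=0}^m\int_0^\infty w^2|\phi^{(\nu)}|^2\dd s,\qquad
\|\phi\|_*^2=\sum_{\nu=0}^m\int_0^\infty(1+s)w^2|\phi^{(\nu)}|^2\dd s .
\]

\begin{lemm}\label{factor}
Under Assumption~\ref{A2}, $K^{(\nu)}\in\cA$ for $0\leq\nu\leq2m$. Moreover, there is a kernel $\kappa=(\kappa_1,\kappa_n)$ on $\R_+$ with the following properties.
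\begin{itemize}
\item[(i)] $|\hat\kappa_j|^2=T_j\hat K_j$, and $\kappa^{(\nu)}\in\cA$ for $0\leq\nu\leq m$.
\item[(ii)] $\kappa^{(\nu)}(0)=0$ for $\nu<m-1$, and $\kappa_j^{(m-1)}(0)=\varsigma_j:=\sqrt{T_j\gamma_j}$.
\item[(iii)] The map $h\mapsto\kappa*h$ is an isomorphism from $L^2(\R_+)$ onto $\{\psi\in W^{m,2}(\R_+):\jet\psi(0)=0\}$, and likewise on $[0,1]$. Furthermore, $\|wh\|_{L^2}\leq C\|\kappa*h\|_w$.
\end{itemize}
\end{lemm}
The proof is in the Appendix. If $\Lambda^{(\nu)}\in\cA$ for $\nu\leq m$, then Tonelli's theorem and $\sigma>1$ give
\begin{equation}\label{HS}
\int_0^\infty\|\Lambda(\cdot+u)\|_*^2\dd u\leq\sum_{\nu=0}^m\int_0^\infty(1+s)^2w^2|\Lambda^{(\nu)}|^2\dd s<\infty .
\end{equation}

Consider \eqref{chain}--\eqref{bath} with a given continuous $F$. It has a unique local solution by Picard iteration, and Plancherel's identity gives
\begin{equation}\label{energy}
H(q_u,p_u)+D(u)=H(q_0,p_0)+\int_0^uF\cdot\pb\dd t,\qquad
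D(u)=\frac1{4\pi}\sum_j\int_\R\hat K_j\,\big|\widehat{p_j\mathbf 1_{[0,u]}}\big|^2\dd\omega .
\end{equation}
Since $D\geq0$, we obtain
\begin{equation}\label{apriori}
\sup_{u\leq t}H(q_u,p_u)^{1/2}\leq H(q_0,p_0)^{1/2}+\sqrt2\int_0^t|F|\dd s .
\end{equation}
Hence the solution is global. By Gronwall's lemma, it is Lipschitz in $(q_0,p_0,F)$ on bounded subsets of $\R^{2nd}\times C([0,t])$.

Let $B$ be a Brownian motion in $\R^{2d}$. Put $N^{[\nu]}(t)=\int_0^t\kappa^{(\nu)}(t-u)\dd B_u$ for $\nu\leq m$, and $N=N^{[0]}$. By Lemma~\ref{factor}(ii) and the stochastic Fubini theorem, $N$ is of class $C^{m-1}$, and
\begin{equation}\label{Nreg}
\jet N(0)=0,\qquad N^{(\nu)}=N^{[\nu]}\ \ (\nu<m),\qquad \mathrm dN^{(m-1)}=N^{[m]}\dd t+\varsigma\dd B .
\end{equation}

\begin{defi}
Let $Z=\R^{2nd}\times W^{m,2}(\R_+;\R^{2d})$. For $z=(q_0,p_0,\phi)\in Z$, let $(q,p)$ solve \eqref{chain}--\eqref{bath} with $F=\phi+N$. The \emph{lifted process} started from $z$ is $z_t=(q_t,p_t,\phi_t)$, where
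\begin{equation}\label{lift}
\phi_t=\phi(t+\cdot)+\eta_t-\int_0^tK(\cdot+t-u)\pb_u\dd u,\qquad \eta_t=\int_0^t\kappa(\cdot+t-u)\dd B_u .
\end{equation}
A random initial state is always taken independent of $B$.
\end{defi}

The integrals in \eqref{lift} are well defined in $W^{m,2}$ by \eqref{HS}. By uniqueness, $(z_{t+s})_{s\geq0}$ is the lifted process started from $z_t$ and driven by $B_{t+\cdot}-B_t$. Also, $z_t$ and $(q,p)$ depend continuously on $z$. Thus the lift is a Markov process on $Z$ with the Feller property.

The original model is recovered from the \emph{thermal profile}
\begin{equation}\label{thermal}
\phi=\int_{-\infty}^0\kappa(\cdot-u)\dd B_u ,
\end{equation}
where $B$ is extended to negative times. Indeed, $\phi+N$ is then stationary with covariance \eqref{fdt}. By \eqref{HS}, this profile is Gaussian with $\bE\|\phi\|_*^2<\infty$. Other profiles account for a prehistory of the chain, or for the term $-K_j(t)q_j(0)$ produced by the Hamiltonian derivation.

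Finally, we single out the coordinates that the control has to match. Let $F\in C^{m-1}$, and put $\xi_\nu(t)=F^{(\nu)}(t)-\int_0^tK^{(\nu)}(t-u)\pb_u\dd u$ for $\nu<m$. Differentiating \eqref{bath} gives
\[
f^{(\nu)}(t)=\xi_\nu(t)-\sum_{r=0}^{\nu-1}K^{(\nu-1-r)}(0)\,\partial^r\pb_t,\qquad \nu<m .
\]
By \eqref{chain}, $\partial^r\pb$ is a smooth function of $q,p,f,\dots,f^{(r-1)}$. These relations are triangular. Hence there is a diffeomorphism $\Gamma$ of $\R^{d_*}$, where $d_*=(2n+2m)d$, such that
\[
(q_t,p_t,\jet f(t))=\Gamma(q_t,p_t,\xi_0(t),\dots,\xi_{m-1}(t)).
\]
We call the left-hand side the \emph{local state} at time $t$. For the lifted process, $\xi_\nu(t)=\phi_t^{(\nu)}(0)$. Its local state is therefore $x(z_t)$, where
\[
x(q,p,\phi):=\Gamma(q,p,\jet\phi(0)).
\]

\section{Main results}\label{results}

\begin{theo}\label{main}
Suppose that Assumptions~\ref{A1} and~\ref{A2} hold and that
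\begin{equation}\label{balance}
m(k-2)<k .
\end{equation}
Let $T_1,T_n>0$ be arbitrary. Then the following hold.
\begin{itemize}
\item[(i)] The lifted process has exactly one invariant probability measure $\pi$ on $Z$.
\item[(ii)] Let $\mathbf P_*$ be the law of $(q_s,p_s)_{s\geq0}$ on $C(\R_+;\R^{2nd})$ when $z_0$ has law $\pi$. For every initial law on $Z$, the law of $z_t$ converges weakly to $\pi$, and
\[
\Delta(t):=d_\TV\big(\Law((q_{t+s},p_{t+s})_{s\geq0}),\mathbf P_*\big)\longrightarrow0\qquad\text{as }t\to\infty .
\]
\item[(iii)] Consider \eqref{chain}--\eqref{fdt} with deterministic $(q_0,p_0)$. For every $\beta\in(0,\alpha-1)$ there is a constant $C$ such that
\[
\Delta(t)\leq C\big(H(q_0,p_0)/t\big)^\beta,\qquad t>0 .
\]
In the exponential case there are constants $c,C>0$ such that
\[
\Delta(t)\leq C\exp\big(CH(q_0,p_0)-ct\big),\qquad t\geq0 .
\]
\end{itemize}
\end{theo}

\begin{rem}
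At energy $E$, the fastest oscillations of the chain have frequency of order $E^{1/2-1/k}$. A bath of order $m$ sees the boundary velocity through the filter $(1+\partial)^{-m}$. For these oscillations the filtered velocity has size $E^{1/2-m(1/2-1/k)}$. Condition \eqref{balance} says that this size tends to infinity with $E$.
\end{rem}

\begin{cor}\label{cor1}
Let Assumption~\ref{A1} hold. Suppose that each $K_j$ is even and continuous, belongs to $W^{2,2}(0,\infty)$, and satisfies $K_j'(0)<0$ and $\hat K_j>0$. Suppose also that $(1+t)^\alpha(|K_j|+|K_j''|)\in L^2(0,\infty)$ for some $\alpha>1$. Then the conclusions of Theorem~\ref{main} hold, with no further restriction on $k$.
\end{cor}
\begin{proof}
Assumption~\ref{A2} holds with $m=1$, $\gamma_j=-2K_j'(0)$ and $L_j(t)=(K_j-K_j'')(|t|)$. Condition \eqref{balance} is then automatic.
\end{proof}

\begin{exam}
Take $U(r)=(|r|^2-1)^2$ and $V(r)=|r|^2/2+|r|^4/4$, and arbitrary temperatures.
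\begin{itemize}
\item Let $K_j(t)=(1+|t|)^{-\vartheta}$ with $\vartheta>3/2$. This kernel is a mixture of exponentials, so $\hat K_j>0$. Corollary~\ref{cor1} gives convergence at the rate $t^{-\beta}$ for every $\beta<\vartheta-3/2$.
\item Let $K_j(t)=(1-|t|)_+^2$. Then $\hat K_j(\omega)=4(\omega-\sin\omega)/\omega^3>0$, and $L_j$ has compact support. The convergence is exponential.
\end{itemize}
Neither spectral density is rational.
\end{exam}

\section{Proof of the main theorem}\label{proof}

The hypotheses of Theorem~\ref{main} are in force throughout this section. For $z=(q,p,\phi)$, put
\[
|z|_w=|q|+|p|+\|\phi\|_w,\qquad \cE(z)=H(q,p)+\|\phi\|_*^2 .
\]
Section~\ref{pre} shows that the lift spends most of its time in a fixed ball for $|\cdot|_w$. Section~\ref{cnr} contains the two steps of the C-n-R strategy. In the control step, two copies started in that ball reach the same local state with positive probability. In the reimbursement step, a shift of the noise keeps their chains identical. Section~\ref{end} combines these facts.

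\subsection{Preliminaries}\label{pre}

We use Gaussian concentration in the following form \cite{Bo98}.
\begin{itemize}
\item[(G)] Let $\Theta$ be a Hilbert--Schmidt operator from $L^2(\R_+;\R^{2d})$ to a Hilbert space, and let $\Theta\dot B$ be the corresponding Wiener integral. Then, for $t>0$,
\[
\bP\big(\|\Theta\dot B\|>\|\Theta\|_{\mathrm{HS}}+\sqrt{2t}\,\|\Theta\|_{\mathrm{op}}\big)\leq e^{-t}.
\]
\end{itemize}
For a kernel $\Lambda$, write $\cM^\Lambda_uv=\int_0^u\Lambda(\cdot+u-r)v(r)\dd r$.

\begin{lemm}\label{memory}
Suppose that $\Lambda^{(\nu)}\in\cA$ for $\nu\leq m$. Then, for all real $u\geq0$ and all integers $t\geq1$,
\[
\|\cM_u^\Lambda v\|_*\leq C\|v\|_{L^2(0,u)},\qquad \sum_{i=1}^t\|\cM_i^\Lambda v\|_w^2\leq C\|v\|_{L^2(0,t)}^2 .
\]
\end{lemm}
\begin{proof}
The first bound follows from \eqref{HS} and the Cauchy--Schwarz inequality. For the second, fix $\nu\leq m$ and $s\geq0$. Put $a_l(s)=\|\Lambda^{(\nu)}\|_{L^2(s+l,s+l+1)}$ for integers $l\geq0$. Then
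\[
|(\cM_i^\Lambda v)^{(\nu)}(s)|\leq\sum_{l=0}^{i-1}a_l(s)\|v\|_{L^2(i-l-1,i-l)} .
\]
The Cauchy--Schwarz inequality also gives $\sum_la_l(s)\leq Cw(s)^{-1}(1+s)^{1/2-\sigma}$. By the discrete Young inequality,
\[
w(s)^2\sum_{i=1}^t|(\cM_i^\Lambda v)^{(\nu)}(s)|^2\leq C(1+s)^{1-2\sigma}\|v\|^2_{L^2(0,t)} .
\]
The right-hand side is integrable in $s$ because $\sigma>1$.
\end{proof}

Define the filtered boundary velocity $y=e_m*\pb$. It satisfies $(1+\partial)^my=\pb$ and $\jet y(0)=0$.

\begin{lemm}\label{diss}
Let $t\geq\cE(z)$ and $0\leq u\leq t$. With probability at least $1-Ce^{-t}$,
\[
H(q_u,p_u)+|\jet y(u)|^2+\int_0^u|y|^2\dd s+\int_0^t|F|^2\dd s\leq Ct .
\]
\end{lemm}
\begin{proof}
Let $y^u=e_m*(\pb\mathbf 1_{[0,u]})$. This function equals $y$ on $[0,u]$. On $(u,\infty)$ it solves $(1+\partial)^my^u=0$ with initial data $\jet y(u)$. All norms on the finite-dimensional solution space of this equation are equivalent. Hence \eqref{lower} and \eqref{energy} give
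\[
D(u)\geq c\int_0^\infty|y^u|^2\dd s\geq c\Big(\int_0^u|y|^2\dd s+|\jet y(u)|^2\Big).
\]

Put $F^{[\nu]}=\phi^{(\nu)}+N^{[\nu]}$. We substitute $\pb=(1+\partial)^my$ and move the derivatives onto $F$. By \eqref{Nreg} and $\jet y(0)=0$,
\[
\int_0^uF\cdot\pb\dd s\leq C|\jet y(u)|\,|\jet F(u)|+C\sum_{\nu=0}^m\int_0^u|y|\,|F^{[\nu]}|\dd s+M_u ,
\]
where $M_u=(-1)^m\int_0^u\varsigma y\cdot\mathrm dB$. Note that $\langle M\rangle_u\leq C\int_0^u|y|^2\dd s$. Inserting both estimates in \eqref{energy} and using Young's inequality, we obtain
\begin{align*}
&H(q_u,p_u)+c\Big(|\jet y(u)|^2+\int_0^u|y|^2\dd s\Big)\\
&\qquad\leq H(q_0,p_0)+C\|\phi\|^2+C|\jet N(u)|^2+C\sum_{\nu=0}^m\int_0^t|N^{[\nu]}|^2\dd s+\big(M_u-c\langle M\rangle_u\big).
\end{align*}

The first two terms on the right are at most $Ct$. By the exponential martingale inequality, the last term exceeds $t/(2c)$ with probability at most $e^{-t}$. The Gaussian vector $\jet N(u)$ has bounded variance. The operator defining $N^{[\nu]}\in L^2(0,t)$ has Hilbert--Schmidt norm at most $C\sqrt t\,\|\kappa^{(\nu)}\|_{L^2}$ and operator norm at most $C\|\kappa^{(\nu)}\|_{L^1}$. Thus (G) bounds the remaining terms, and also $\int_0^t|F|^2\dd s$.
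\end{proof}

The next lemma is deterministic. It is the only place where \eqref{balance} is used.

\begin{lemm}\label{obs}
Fix matrices $c_0,\dots,c_{m-1}$ and $M>0$. Let $(q,p)$ solve \eqref{chain} on $[0,1]$ with a continuous force $f$. Suppose that $y\in C^m([0,1])$ satisfies
\[
(1+\partial)^my=\pb,\qquad \|y\|_{L^2(0,1)}+\Big\|f+\sum_{\nu<m}c_\nu y^{(\nu)}\Big\|_{L^2(0,1)}\leq M .
\]
Then $H(q,p)+|\jet y|\leq C_M$ on $[0,1]$, where $C_M$ does not depend on the solution.
\end{lemm}
\begin{proof}
Interpolation on $[0,1]$ gives, for every $\epsilon>0$,
\begin{equation}\label{interp}
\|y\|_{W^{m,2}}\leq C(\|\pb\|_{L^2}+M),\qquad \|y\|_{W^{m-1,2}}\leq\epsilon\|\pb\|_{L^2}+C_\epsilon M .
\end{equation}
By the first inequality, it suffices to bound $H$. Suppose that there is a sequence of solutions with $E:=\max_{[0,1]}H\to\infty$. All asymptotic statements below refer to this sequence.

We have $|p|\leq\sqrt{2E}$, so \eqref{interp} gives $\|f\|_{L^2}=o(\sqrt E)$. Since $\dot H=f\cdot\pb$, it follows that $H=E+o(E)$ uniformly on $[0,1]$. Put $r_i=q_{i+1}-q_i$ and $\lambda=E^{1/2-1/k}\geq1$. Assumption~\ref{A1} yields
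\[
|q_i|\leq CE^{1/k_0},\qquad |r_i|\leq CE^{1/k},\qquad |\nabla\Phi(q)|\leq C\lambda\sqrt E .
\]
Consequently,
\begin{equation}\label{modulus}
|p(t)-p(t')|\leq C\lambda\sqrt E\,|t-t'|+o(\sqrt E).
\end{equation}
Let $I=[1/4,3/4]$.

\emph{Step 1: $\|p_1\|_{L^2(I)}=o(\sqrt E)$.} Fix $\epsilon\in(0,1/4)$, and let $\rho_h$ be a standard mollifier supported in $[-h,h]$, where $h=\epsilon/\lambda$. By \eqref{modulus}, $|p_1-\rho_h*p_1|\leq C\epsilon\sqrt E+o(\sqrt E)$ on $I$. Moreover, $\rho_h*p_1=((1+\partial)^m\rho_h)*y_1$ on $I$. Therefore
\[
\|\rho_h*p_1\|_{L^2(I)}\leq Ch^{-m}M=C\epsilon^{-m}M\lambda^m=o(\sqrt E)
\]
by \eqref{balance}. Since $\epsilon$ is arbitrary, the assertion follows.

\emph{Step 2: $\|p\|_{L^2(I)}=o(\sqrt E)$.} Otherwise $\int_I|p|^2\dd t\geq c_*E$ along a subsequence, for some $c_*>0$. Divide $I$ into $\lceil\lambda\rceil$ equal intervals. Since $|p|^2\leq2E$, the mean of $|p|^2$ is at least $c_*E$ on a fraction at least $c_*/2$ of them. By Step~1, one of these intervals, say $J$, also has the property that the mean of $|p_1|^2$ is $o(E)$.

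Parametrize $J$ affinely by $[0,1]$, and put $\tilde p_i=p_i/\sqrt E$ and $\tilde r_i=r_i/E^{1/k}$. If $k_0=k$, also put $\tilde q_i=q_i/E^{1/k}$. Along a further subsequence, $\lambda|J|\to\theta\in[1/4,1/2]$. By \eqref{modulus} and the Arzel\`a--Ascoli theorem, we may also assume that the rescaled functions converge uniformly. Passing to the limit in the integral form of \eqref{chain}, and keeping the same names for the limits, we get
\[
\tilde r_i'=\theta(\tilde p_{i+1}-\tilde p_i),\qquad
\tilde p_i'=\theta\big(v(\tilde r_i)-v(\tilde r_{i-1})-\tilde u_i\big),\qquad v(r)=a_V|r|^{k-2}r .
\]
Terms containing $\tilde r_0$ or $\tilde r_n$ are omitted. If $k_0<k$, then $\tilde u_i=0$. If $k_0=k$, then $\tilde u_i=a_U|\tilde q_i|^{k-2}\tilde q_i$ and $\tilde q_i'=\theta\tilde p_i$. The limit satisfies $\tilde p_1\equiv0$ and $\int_0^1|\tilde p|^2\geq c_*$.

Suppose that $\tilde p_1\equiv\dots\equiv\tilde p_i\equiv0$ for some $i<n$. Then $\tilde u_i$ is constant, and so is $\tilde r_{i-1}$ if $i>1$. The equation for $\tilde p_i$ shows that $v(\tilde r_i)$ is constant. Since $v$ is injective, $\tilde r_i$ is constant, and hence $\tilde p_{i+1}\equiv0$. By induction $\tilde p\equiv0$, which is a contradiction.

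\emph{Step 3: the virial identity.} Take a smooth $\chi\geq0$ supported in $I$ with $\int\chi=1$. We differentiate $q\cdot p$ and use Step~2 together with $|q|\leq C\sqrt E$. This gives
\[
\int\chi\,q\cdot\nabla\Phi(q)\dd t=\int\Big(\chi|p|^2+\chi'q\cdot p+\chi\sum_{j\in\{1,n\}}q_j\cdot f_j\Big)\dd t=o(E).
\]
On the other hand, Assumption~\ref{A1} implies $q\cdot\nabla\Phi(q)\geq\Phi(q)-C$. By Step~2, $\int\chi\Phi(q)\dd t=E+o(E)$. This contradiction proves the lemma.
\end{proof}

\begin{prop}\label{rec}
There are constants $C_1,R$ such that the following hold whenever $t\geq\cE(z)$.
\begin{itemize}
\item[(i)] For each $u\in[0,t]$, we have $\bP(\cE(z_u)>C_1t)\leq Ce^{-t}$.
\item[(ii)] If $t$ is an integer, then $\bP\big(\#\{1\leq i\leq t:|z_i|_w>R\}>t/4\big)\leq Ce^{-t}$.
\end{itemize}
\end{prop}
\begin{proof}
Put $\tilde K=(1+\partial)^mK$ on $(0,\infty)$. Substituting $\pb=(1+\partial)^my$ in \eqref{lift} and integrating by parts gives
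\begin{equation}\label{decomp}
\phi_u=\phi(u+\cdot)+\eta_u-\sum_{\nu<m}A_\nu\,y^{(\nu)}(u)-\cM_u^{\tilde K}y .
\end{equation}
Here each $A_\nu$ is a linear combination of $K,\dots,K^{(m-1)}$. By Lemma~\ref{factor}, $\|A_\nu\|_*<\infty$, and Lemma~\ref{memory} applies to $\tilde K$ and to $\kappa$. Moreover, $\|\phi(u+\cdot)\|_*\leq\|\phi\|_*$, and $\bE\|\eta_u\|_*^2\leq C$ by \eqref{HS}. Thus (i) follows from \eqref{decomp}, Lemmas~\ref{memory} and~\ref{diss}, and (G).

For (ii), evaluating \eqref{decomp} at $0$ gives
\[
f+\sum_{\nu<m}A_\nu(0)y^{(\nu)}=g,\qquad\text{where }g:=F-\tilde K*y .
\]
Define
\[
b_i=\int_{i-1}^i(|y|^2+|g|^2)\dd s+\|\phi(i+\cdot)\|_w^2+\|\eta_i\|_w^2+\|\cM_i^{\tilde K}y\|_w^2 .
\]
We bound the sum of these terms over $1\leq i\leq t$.
\begin{itemize}
\item The first and last terms are controlled by Lemma~\ref{diss} with $u=t$, Lemma~\ref{memory}, and $\tilde K\in L^1$.
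\item Since $w$ is non-decreasing on $\R_+$, we have $\sum_{i\geq1}\|\phi(i+\cdot)\|_w^2\leq\|\phi\|_*^2\leq t$.
\item Consider the operator defining $(\eta_1,\dots,\eta_t)$, with the norm $(\sum_i\|\cdot\|_w^2)^{1/2}$. Its Hilbert--Schmidt norm is at most $C\sqrt t$ by \eqref{HS}. Its operator norm is at most $C$ by Lemma~\ref{memory}. So (G) applies.
\end{itemize}
Hence $\sum_{i\leq t}b_i\leq C't$ with probability at least $1-Ce^{-t}$, for a constant $C'$. On this event, at most $t/4$ indices satisfy $b_i>4C'$. For every other index, Lemma~\ref{obs} on $[i-1,i]$ bounds the energy and $|\jet y|$ at time $i$. Then \eqref{decomp} bounds $\|\phi_i\|_w$. This determines $R$.
\end{proof}

\subsection{Key estimates for the C-n-R strategy}\label{cnr}

We recall two standard facts. The first is that maximal couplings can be chosen measurably; see \cite[Section 1.2]{KS12}. Together with disintegration, this gives the following statement.
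\begin{itemize}
\item[(M)] Let $\Xi$ and $\Xi'$ be maps from a Wiener space to a Polish space, jointly measurable in the path and in a Polish parameter. There is a coupling $(B,B')$ of two Wiener measures, measurable in the parameter, such that
\[
\bP(\Xi(B)\neq\Xi'(B'))=d_\TV\big(\Law(\Xi(B)),\Law(\Xi'(B'))\big).
\]
\end{itemize}
The second is the Cameron--Martin theorem. On a finite or infinite time interval $I$, and with $\mathcal N$ a standard normal variable, it gives
\begin{equation}\label{CM}
d_\TV\Big(\Law\Big(B-\int_0^\cdot h\Big),\Law(B)\Big)=\bP\big(|\mathcal N|\leq\tfrac12\|h\|_{L^2(I)}\big)\leq\|h\|_{L^2(I)} .
\end{equation}

Below, primes distinguish a second copy of the lifted process, started from $z'$ and driven by $B'$.

\begin{lemm}[Reimbursement]\label{reimb}
Suppose that $x(z)=x(z')$. Then $\phi'-\phi=\kappa*h$ for a function $h$ satisfying
\[
\|h\|_{L^2}\leq C\|\phi-\phi'\|,\qquad \|wh\|_{L^2}\leq C\|\phi-\phi'\|_w .
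\]
Almost surely on the event that $B'=B-\int_0^\cdot h$ on $[0,u]$, we have $(q',p')=(q,p)$ on $[0,u]$, and
\begin{equation}\label{residual}
\phi_u'-\phi_u=\kappa*\big(h(u+\cdot)\big).
\end{equation}
\end{lemm}
\begin{proof}
Since $\Gamma$ is injective, the two states have the same $(q,p)$, and $\jet(\phi'-\phi)(0)=0$. Lemma~\ref{factor}(iii) provides $h$. On the stated event, $\phi'+N'=\phi+N$ on $[0,u]$. The two chains therefore coincide on that interval. By \eqref{lift},
\[
(\phi_u'-\phi_u)(s)=(\kappa*h)(u+s)-\int_0^u\kappa(u+s-r)h(r)\dd r=\int_0^s\kappa(s-r)h(u+r)\dd r .\qedhere
\]
\end{proof}

\begin{prop}[Control]\label{control}
For every $R>0$ there are $\delta,M>0$ with the following property. If $|z|_w,|z'|_w\leq R$, there is a coupling $(B,B')$ on $[0,1]$, measurable in $(z,z')$, such that
\[
\bP\big(x(z_1)=x(z_1'),\ |z_1|_w\leq M,\ |z_1'|_w\leq M\big)\geq\delta .
\]
\end{prop}
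\begin{proof}
Let $a_*$ and $\epsilon$ be given by Lemma~\ref{steer} in the Appendix. Let $D_1$ and $D_2$ be the closed balls in $\R^{d_*}$ with center $a_*$ and radii $\epsilon$ and $2\epsilon$. We first prove that there is $c_R>0$ such that
\begin{equation}\label{minor}
\bP(x(z_1)\in A)\geq c_R|A|^2\qquad\text{for all Borel }A\subset D_1\text{ and all }|z|_w\leq R .
\end{equation}

Write $\Psi(q,p,F)$ for the local state at time $1$ of the solution of \eqref{chain}--\eqref{bath} started from $(q,p)$. This map is Lipschitz on bounded subsets of $\R^{2nd}\times C^{m-1}([0,1])$. For $z=(q,p,\phi)$ we have $x(z_1)=\Psi(q,p,\phi+N)$. By compactness, it suffices to prove \eqref{minor} when $(q,p,\jet\phi(0))$ lies in a small neighborhood of a given point $(\bar q,\bar p,\bar\xi)$.

Apply Lemma~\ref{steer} to the local state $\Gamma(\bar q,\bar p,\bar\xi)$. It gives forces $f^a$, for $a\in D_2$, and corresponding solutions $(q^a,p^a)$ of \eqref{chain}. Put
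\[
F^a(t)=f^a(t)+\int_0^tK(t-u)(p^a_u)^{\mathrm b}\dd u .
\]
Then $a\mapsto F^a$ is Lipschitz from $D_2$ to $W^{m,2}(0,1)$. Moreover, $\jet F^a(0)=\bar\xi$ and $|\Psi(\bar q,\bar p,F^a)-a|\leq\epsilon/2$.

Let $P$ be the polynomial of degree less than $m$ with $\jet P(0)=\jet\phi(0)-\bar\xi$. Choose the neighborhood and $\rho>0$ small. Then, on the event $\Omega_\rho=\{\|N\|_{C^{m-1}([0,1])}\leq\rho\}$, the map
\[
G(a)=\Psi(q,p,F^a+P+N)
\]
satisfies $|G(a)-a|\leq\epsilon$ on $D_2$. It also has a Lipschitz constant $L$ that is independent of $z$ and $N$. A centered Gaussian measure on a separable Banach space charges every ball around the origin, so $\bP(\Omega_\rho)>0$.

For $b\in D_1$, the map $a\mapsto b+a-G(a)$ sends $D_2$ into itself. By Brouwer's theorem, $G(D_2)\supset D_1$ on $\Omega_\rho$. Hence $|G^{-1}(A)|\geq L^{-d_*}|A|$ on that event, and Fubini's theorem gives
\begin{equation}\label{fubini}
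\int_{D_2}\bP\big(\Psi(q,p,F^a+P+N)\in A\big)\dd a\geq L^{-d_*}\bP(\Omega_\rho)\,|A| .
\end{equation}

We now pay for the control. The function $F^a+P-\phi$ has zero jet at $0$ and is bounded in $W^{m,2}(0,1)$. By Lemma~\ref{factor}(iii), it equals $\kappa*h^a$ on $[0,1]$, with $\|h^a\|_{L^2(0,1)}$ bounded uniformly in $a$ and $z$. The Cameron--Martin theorem and the Cauchy--Schwarz inequality bound the integrand in \eqref{fubini} by
\[
\exp\big(\|h^a\|_{L^2}^2/2\big)\,\bP(x(z_1)\in A)^{1/2}.
\]
This proves \eqref{minor}.

For any Borel set $A\subset\R^{d_*}$, one of $D_1\cap A$ and $D_1\setminus A$ has measure at least $|D_1|/2$. Thus \eqref{minor} implies
\[
d_\TV\big(\Law(x(z_1)),\Law(x(z_1'))\big)\leq1-2\delta,\qquad \delta:=c_R|D_1|^2/8 .
\]
Take the coupling provided by (M). By \eqref{apriori} and \eqref{lift}, $\bE|z_1|_w$ is bounded for $|z|_w\leq R$. It remains to choose $M$ so that $\bP(|z_1|_w>M)\leq\delta/2$ for all such $z$.
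\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{end}

For the lift started from $z$, put
\[
\mathsf L_t(z)=\big(\Law((q_{t+s},p_{t+s})_{s\geq0}),\ \Law(z_t)\big).
\]
We measure such pairs by the complete metric $\mathsf d$, the sum of $d_\TV$ in the first component and $d_{\mathrm{BL}}$ in the second. We write $\varepsilon(t)$ for a bound of the form $Ct^{-\beta}$, or $Ce^{-ct}$ in the exponential case. The theorem will follow from two claims.

\begin{claim}\label{c1}
If $t\geq6(\cE(z)+\cE(z'))$, then $\mathsf d(\mathsf L_t(z),\mathsf L_t(z'))\leq\varepsilon(t)$.
\end{claim}

\begin{claim}\label{c2}
There are a pair $\mathsf L_\infty$ and a constant $C_2$ such that $\mathsf d(\mathsf L_t(z),\mathsf L_\infty)\leq\varepsilon(t)$ whenever $t\geq C_2\cE(z)$.
\end{claim}

\subsubsection{Proof of Claim~\ref{c1}: the coupling}

Take $R$ from Proposition~\ref{rec}, and then $\delta,M$ from Proposition~\ref{control}. Call an integer time $i$ \emph{good} if $|z_i|_w,|z_i'|_w\leq R$. We construct $(B,B')$ in successive pieces. Consider an integer time at which no attempt is in progress. If it is not good, we use independent Brownian increments for one unit of time. If it is good, we start an \emph{attempt}, which consists of the following stages.
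\begin{itemize}
\item \emph{Stage $0$} has length one and uses the coupling of Proposition~\ref{control}. It succeeds if the event in that proposition occurs. In that case, Lemma~\ref{reimb} applied to the resulting states gives a function $h$ with $\|wh\|_{L^2}\leq M'$, where $M'$ is a constant.
\item \emph{Stage $l\geq1$} occupies the interval $I_l=[2^{l-1}-1,2^l-1]$, with time counted from the end of stage $0$. By (M), we couple the increments so as to maximize the probability that $\mathrm dB'=\mathrm dB-h\dd t$ throughout $I_l$. The stage succeeds if this happens.
\end{itemize}
An attempt ends at the end of its first unsuccessful stage. Given the past, the length of the next piece is known, and each of its two marginals is Wiener measure. Hence $B$ and $B'$ are Brownian motions, and Proposition~\ref{rec} applies to each copy.

By \eqref{CM}, the conditional probability that stage $l\geq1$ fails is at most
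\[
\epsilon_l=\min\Big\{\bP(|\mathcal N|\leq M'/2),\ \frac{M'}{w(2^{l-1}-1)}\Big\}.
\]
These numbers are less than one, and they are summable. Let $S\in\{1,2,4,\dots,\infty\}$ be the duration of an attempt. Conditionally on the past at its start,
\begin{equation}\label{duration}
\bP(S=\infty\mid\text{past})\geq\delta_1:=\delta\prod_{l\geq1}(1-\epsilon_l)>0,\qquad
\bP(S=2^l\mid\text{past})\leq\epsilon_l\quad(l\geq1).
\end{equation}

Let $S_a$ be the duration of the $a$-th attempt if that attempt takes place and fails, and put $S_a=0$ otherwise. Let $\Sigma=\sum_aS_a$. The $a$-th attempt takes place with probability at most $(1-\delta_1)^{a-1}$.

For the polynomial weight, \eqref{duration} and $\beta<\beta_0$ give $\bE S_a^\beta\leq C(1-\delta_1)^{a-1}$. Thus $\bE\Sigma^\beta\leq C$, by Minkowski's inequality if $\beta\geq1$ and by subadditivity if $\beta<1$. For the exponential weight, \eqref{duration} allows us to choose $c>0$ so small that
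\[
\bE[e^{cS}\mathbf 1_{\{S<\infty\}}\mid\text{past}]\leq1-\delta_1/2 .
\]
Summing over the number of failed attempts gives $\bE e^{c\Sigma}\leq\sum_{a\geq0}(1-\delta_1/2)^a$. In both cases, $\bP(\Sigma\geq t)\leq\varepsilon(t)$.

Let $\tau$ be the end of stage $0$ of the attempt that never fails, with $\tau=\infty$ if there is no such attempt. Put $t'=\lfloor t/2\rfloor-1$, so that $t'\geq\max\{\cE(z),\cE(z')\}$. By Proposition~\ref{rec}(ii), at least $t'/2$ of the times $1,\dots,t'$ are good, except on an event of probability at most $Ce^{-t'}$. Every good time belongs to an attempt, where an attempt starting at $i$ occupies $[i,i+S)$. If $\tau>t'+1$, all good times up to $t'$ belong to failed attempts. Therefore
\[
\bP(\tau>t/2)\leq Ce^{-t'}+\bP(\Sigma\geq t'/2)\leq\varepsilon(t).
\]
On $\{\tau\leq t/2\}$, Lemma~\ref{reimb} shows that the two chains agree from time $\tau$ on. By \eqref{residual} and Lemma~\ref{factor}(iii), on the same event,
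\[
\|\phi_t-\phi_t'\|\leq C\|h\|_{L^2(t-\tau,\infty)}\leq C/w(t/2).
\]
This proves Claim~\ref{c1}.

\subsubsection{Proof of Claim~\ref{c2}: construction of the steady state}

Put $c_1=1/(6+6C_1)$. Let $t\geq\cE(z)/c_1$ and $0\leq u\leq c_1t$. Apply Proposition~\ref{rec}(i) with $c_1t$ in place of $t$. It shows that $6(\cE(z)+\cE(z_u))\leq t$ with probability at least $1-Ce^{-c_1t}$. The Markov property gives $\mathsf L_{t+u}(z)=\bE\,\mathsf L_t(z_u)$, so Claim~\ref{c1} yields
\[
\mathsf d(\mathsf L_t(z),\mathsf L_{t+u}(z))\leq\varepsilon(t)+Ce^{-c_1t}.
\]
Summing this estimate along the times $(1+c_1)^lt$, $l\geq0$, we obtain
\[
\sup_{t''\geq t}\mathsf d(\mathsf L_t(z),\mathsf L_{t''}(z))\leq\varepsilon(t).
\]
Thus $\mathsf L_t(z)$ converges at the asserted rate. By Claim~\ref{c1}, the limit is the same for all $z$ with $\cE(z)<\infty$. This proves Claim~\ref{c2}.

\subsubsection{Conclusion}

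Write $\mathsf L_\infty=(\mathbf P_*,\pi)$. By the Feller property, $\pi$ is invariant. The law of $(q,p)$ depends weakly continuously on the initial state. Hence, by the Markov property, $\mathbf P_*$ is the law of $(q,p)$ started from $\pi$.

Now let $z\in Z$ be arbitrary, and let $\epsilon>0$. Cutting off its profile far from the origin gives a state $z'$ with
\[
\cE(z')<\infty,\qquad x(z')=x(z),\qquad \|\phi-\phi'\|\leq\epsilon .
\]
Apply Lemma~\ref{reimb}, together with (M) and \eqref{CM} on the whole half-line. This gives $\mathsf d(\mathsf L_t(z),\mathsf L_t(z'))\leq C\epsilon$ for all $t$. Therefore $\mathsf L_t(z)\to\mathsf L_\infty$ for every $z\in Z$. Dominated convergence extends this to every initial law, which proves (ii). Applying (ii) to an invariant initial law proves the uniqueness in (i).

For (iii), use the thermal profile \eqref{thermal} and condition on it. If $t\geq2C_2H(q_0,p_0)$, then Claim~\ref{c2} and Fernique's theorem give
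\[
\Delta(t)\leq\varepsilon(t)+\bP\big(\|\phi\|_*^2>t/(2C_2)\big)\leq\varepsilon(t)+Ce^{-ct}.
\]
For smaller $t$, the asserted bounds follow from $\Delta(t)\leq1$ after enlarging $C$. The theorem is proved.\qed

\subsection{Some remarks on the proof of the main theorem}

\subsubsection{Two by-products}

The proof never uses that the spectral density of the noise is proportional to $\hat K_j$. The theorem therefore remains true if $T_j\hat K_j$ is replaced, in the definition of the noise, by any function of the form in Assumption~\ref{A2} with the same $m$ and the same decay.

Next, fix $z$ with $\cE(z)<\infty$. Proposition~\ref{rec}(i) and Claim~\ref{c2} give $\pi(H>C_1t)\leq Ce^{-t}+\varepsilon(t)$ for large $t$. In the exponential case, the energy thus has an exponential moment in the steady state.

\subsubsection{Limits of the argument}\label{limits}

We do not claim that the polynomial exponent is optimal. Kernels that decay like $t^{-3/2}$ or more slowly are not covered, because Lemma~\ref{memory} needs $\sigma>1$. Spectral densities of non-integer order are not covered either, since both the local state and \eqref{Nreg} require an integer $m$. If \eqref{balance} fails, Step~1 of Lemma~\ref{obs} breaks down, and we have no substitute for it. Finally, we do not treat $k_0>k$. In that regime energy can be trapped in the interior of the chain for long times, even with memoryless baths \cite{HM09}.

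\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{factor}]
This is a weighted form of the classical Wiener--Hopf factorization. We treat one bath and drop its index. In the exponential case we take $\beta_0<\min\{1,\lambda\}$. We have
\[
w(t+s)\leq w(t)w(s),\qquad (1+|t+s|)^\sigma\leq C\big((1+|t|)^\sigma+(1+|s|)^\sigma\big).
\]
Young's inequality therefore gives $\|g*h\|_\cA\leq C\|g\|_\cA\|h\|_\cA$ and $\|w(g*h)\|_{L^2}\leq C\|g\|_\cA\|wh\|_{L^2}$.

Let $\hat G=(1+\omega^2)^{-m}$. On each half-line, every derivative of $G$ is a polynomial times $e^{-|t|}$. Among the distributional derivatives of order at most $2m$, only the last has a singular part, and that part is a multiple of the Dirac mass $\delta_0$. Since $K=\gamma G+G*L$, we get $K^{(\nu)}\in\cA$ for $\nu\leq2m$.

Next we show that $\log(1+\hat L/\gamma)=\hat g$ for a real even $g\in\cA$. The range of $1+\hat L/\gamma$ lies in a compact subset of $(0,\infty)$. For the polynomial weight, the Fourier transform maps $\cA$ onto $W^{\alpha,2}(\R)$. Composition with a smooth function vanishing at $0$ preserves the real-valued elements of this space \cite[Theorem 2.87]{BCD11}, so $g\in\cA$.

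In the exponential case, $\hat L$ is analytic in a strip around the real axis. On a thinner strip it is uniformly square integrable along horizontal lines and tends uniformly to zero at infinity. Shrinking the strip again, we may assume that $\operatorname{Re}(1+\hat L/\gamma)\geq c$ there. The logarithm is then analytic in the strip and bounded by $C|\hat L|$. By the Paley--Wiener theorem, $e^{\lambda'|t|}g\in L^2$ for some $\lambda'>0$. We take $\beta_0<\lambda'$.

Put $g_+=g\mathbf 1_{(0,\infty)}$ and $\ell^\pm=\sum_{r\geq1}(\pm g_+)^{*r}/r!$. These series converge in $\cA$, and their sums are supported in $\R_+$. Moreover,
\[
(\delta_0+\ell^+)*(\delta_0+\ell^-)=\delta_0,\qquad |1+\hat\ell^+|^2=e^{2\operatorname{Re}\hat g_+}=1+\hat L/\gamma .
\]
Define $\kappa=\varsigma\,e_m*(\delta_0+\ell^+)$. Properties (i) and (ii) follow from $\hat e_m=(1+\mathrm i\omega)^{-m}$ and $\jet e_m(0)=(0,\dots,0,1)$. They imply that $h\mapsto\kappa*h$ is bounded into the space in (iii). Its inverse is
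\[
\psi\longmapsto\varsigma^{-1}(\delta_0+\ell^-)*(1+\partial)^m\psi .
\]
This operator is causal, and it is bounded both with and without the weight $w$. This proves (iii).
\end{proof}

The last lemma concerns \eqref{chain} with a freely chosen force $f$. As before, the local state is $(q,p,\jet f)$.

\begin{lemm}\label{steer}
Under Assumption~\ref{A1}, there are $a_*\in\R^{d_*}$ and $\epsilon>0$ with the following property. For every $x_0\in\R^{d_*}$ there are solutions $(q^a,p^a,f^a)$ of \eqref{chain} on $[0,1]$, indexed by $|a-a_*|\leq2\epsilon$ and smooth in $(a,t)$, whose local state is $x_0$ at time $0$ and lies within $\epsilon/2$ of $a$ at time $1$.
\end{lemm}
\begin{proof}
Solutions of \eqref{chain} with bounded forces exist for all positive and negative times, by the energy identity. The map $\nabla V$ is onto, because $r\mapsto V(r)-\psi\cdot r$ attains its minimum for every $\psi\in\R^d$. By Sard's theorem, there is an open ball $O$ on which $\nabla V$ is a diffeomorphism onto its image.

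\emph{Step 1: local steering.} Choose $a_*=(q^*,0,0)$ so that all bonds $q^*_{i+1}-q^*_i$ lie in $O$. For $a\in\R^{d_*}$, let $(\tilde q^a,\tilde f^a)$ be the solution whose local state at time $1$ is $a$ and whose force is a polynomial of degree less than $m$. In particular, $\tilde f^{a_*}=0$. Choose $\theta\in(0,1)$ so small that the bonds of $\tilde q^{a_*}$ stay in $O$ on $[1-\theta,1]$.

A smooth solution with bonds in $O$ is determined by the pair $(q_n,f_n)$. Indeed, the equation at site $n$ determines $q_{n-1}$, the equation at site $n-1$ determines $q_{n-2}$, and so on. The equation at site $1$ then determines $f_1$. Each of these steps is local in time. Conversely, every smooth pair sufficiently close in $C^{2n}([1-\theta,1])$ to $(\tilde q_n^{a_*},0)$ generates a solution in this way.

Take a smooth $\chi$ equal to $0$ near $1-\theta$ and to $1$ near $1$. Apply the construction to
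\[
q_n=(1-\chi)\tilde q_n^{a_*}+\chi\tilde q_n^a,\qquad f_n=\chi\tilde f_n^a .
\]
This is possible for $|a-a_*|\leq2\epsilon$ if $\epsilon$ is small. The resulting solution is smooth in $(a,t)$. It agrees with the unforced solution $\tilde q^{a_*}$ near $1-\theta$, and its local state at time $1$ is exactly $a$.

\emph{Step 2: approximate steering.} Consider the subchain of sites $i,\dots,n$, with an external force $\psi$ acting only on site $i$. We show, by descending induction on $i$, that a smooth $\psi$ can steer any initial state arbitrarily close to any target in time $1-\theta$. For $i=n$, choose a smooth path with the required endpoint positions and velocities, and read off $\psi$ from its equation.

Suppose that the assertion holds for some $i>1$. Take a force that steers sites $i,\dots,n$ close to their targets, and approximate it in $L^1$ by a step function $\psi$. Let $q_i$ be the resulting path of site $i$. Since $\nabla V$ is onto, there is a step function $r$ with $-\nabla V(r)=\psi$. The subchain then moves as if site $i-1$ followed the path $q_i-r$.

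Approximate $q_i-r$ in $L^1$ by uniformly bounded smooth paths $q_{i-1}$ that have the required positions and velocities at both endpoints. By Gronwall's lemma, the motion of sites $i,\dots,n$ driven by $q_{i-1}$ converges uniformly to the previous motion. The equation at site $i-1$ now defines a smooth force on that site. This completes the induction.

\emph{Step 3: concatenation.} Use Step~2 with $i=1$ to steer the $(q,p)$-component of $x_0$ close to the position and velocity of $\tilde q^{a_*}$ at time $1-\theta$. Modify the force $(\psi,0)$, by an arbitrarily small amount in $L^1$, so that it has the jet prescribed by $x_0$ at time $0$ and vanishes near $1-\theta$. Continue with the forces from Step~1. By continuous dependence, the final local state is within $\epsilon/2$ of $a$, uniformly for $|a-a_*|\leq2\epsilon$, provided that the error at time $1-\theta$ is small enough.
\end{proof}

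\end{document}
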